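\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\rad}{rad}
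\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\title{Keating--Snaith bounds for cubic, quartic and sextic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the cubic, quartic and sextic twist families of elliptic curves over $\Q$. We prove upper bounds of the conjectured order for the $r$th moment of $L(E,1)$ when $0<r\le 1$, lower bounds of the conjectured order when $r \geq 1$, and the upper bound in the Keating--Snaith central limit theorem. We obtain the corresponding statements for the orders of Tate--Shafarevich groups. All results are unconditional.
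\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The central value $L(E,1)$ of an elliptic curve $E/\Q$ governs both its rational points and the size of its Tate--Shafarevich group, and a basic problem is to describe how this value is distributed among the twists of a fixed curve. Most curves have only quadratic twists. Those with $j$-invariant $0$ or $1728$ have more, and their twists include some of the oldest families in the subject:
\begin{itemize}
\item The cubic twists $x^3+y^3=k$.
\item The quartic twists $y^2=x^3+kx$.
\item The sextic twists $y^2=x^3+k$, known as Mordell curves.
\end{itemize}
For quadratic twists, Radziwi{\l}{\l} and Soundararajan \cite{RS} proved sharp upper bounds for small moments and a one-sided central limit theorem. In this paper we prove such theorems for all the remaining twist families over $\Q$, together with sharp lower bounds for large moments.

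\subsection{The Keating--Snaith conjectures}
Fix $n\in\{3,4,6\}$ and a non-zero integer $D$, and let $E_k$ be the curve in Figure \ref{fig}. Let $\cF$ be the set of $n$th power free positive integers. We write $\cF(X)=\cF\cap[1,X]$, and $\cF^+(X)$ for the subset on which $E_k$ has root number $+1$. Every elliptic curve over $\Q$ with $j=0$ or $1728$ is some $E_k$ with $k \in \cF$, $D=\pm1$ and $n=6$ or $4$. The curves $x^3+y^3=k$ are the case $n=3$, $D=-432$.

\begin{figure}[!h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $n$ & $E_k$ & $c_*$ & $d_*$\\
\hline
\textsf{cubic}, $D$ a square & $3$ & $y^2=x^3+Dk^2$ & $3$ & $1$\\
\textsf{cubic}, $D$ not a square & $3$ & $y^2=x^3+Dk^2$ & $3$ & $1/2$\\
\textsf{quartic} & $4$ & $y^2=x^3+Dkx$ & $2$ & $1$\\
\textsf{sextic} & $6$ & $y^2=x^3+Dk$ & $1$ & $1$\\
\hline
\end{tabular}
\caption{The twist families. A prime exactly dividing $k$ contributes the Tamagawa number $c_*$ if it lies in a certain set of density $d_*$.}\label{fig}
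\end{figure}

\subsubsection{The predictions}
One knows that $L(E_k,1)\geq0$ \cite{Guo}. The families have orthogonal symmetry, so the model of Keating and Snaith \cite{KS} predicts that for every $r>0$,
\begin{equation}\label{eq:KS}
\sum_{k\in\cF(X)}L(E_k,1)^r\asymp X(\log X)^{r(r-1)/2}.
\end{equation}
It also predicts that on $\cF^+(X)$ the quantity $\log L(E_k,1)$ is asymptotically Gaussian, with mean $-\frac12\log\log X$ and variance $\log\log X$. The family $x^3+y^3=k$ has been studied numerically since the work of Zagier and Kramarz \cite{ZK}, and this Gaussian law was observed in it by D\k{a}browski and Szymaszkiewicz \cite[\S6]{DS}.

\subsubsection{Earlier work}
Much is known when the twisting parameter runs over a field containing the $n$th roots of unity. There the twisted second moment has been evaluated by Castillo--de Faveri--Dunn \cite{CFD} and Diaconu--Ion--Pa\c{s}ol--Popa \cite{DIPP}, and McGoldrick \cite{McG} has deduced moment bounds and a one-sided central limit theorem for Hecke characters of order $n$. Those families are unitary, and have about $X$ members of conductor $X$.

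The rational parameters form a much thinner family, with about $X$ members of conductor $X^2$. For higher order twists of elliptic curves, mean values and non-vanishing were obtained from metaplectic Eisenstein series by Lieman \cite{Lie}, Diaconu \cite{Dia} and Diaconu--Tian \cite{DT}. These mean values include imprimitive twists and carry correction weights. We know of no earlier unconditional bound of the order \eqref{eq:KS} in our families, in either direction, for any $r\neq1$.

\subsection{Results}
Below $X$ is large, and implied constants depend on $D$ and $r$.

\begin{thm}\label{thm:moments}
In each family of Figure \ref{fig}, we have
\[
\sum_{k\in\cF(X)}L(E_k,1)^r\ll X(\log X)^{r(r-1)/2}\qquad\text{for }0<r\leq1,
\]
and the reverse bound $\gg$ holds for all real $r\geq1$.
\end{thm}

When $L(E_k,1)\neq0$ the group $\Sha(E_k)$ is finite and the Birch and Swinnerton-Dyer formula holds, by a theorem of Burungale and Flach \cite{BF} completing work of Rubin. This lets us treat the moments of $\#\Sha(E_k)$, for which Delaunay \cite{Del} made conjectures in the quadratic case.

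\begin{thm}\label{thm:sha}
Put $\theta(\beta)=d_*(c_*^{-\beta}-1)$. In each family of Figure \ref{fig}, we have
\[
\sum_{\substack{k\in\cF(X)\\ L(E_k,1)\neq0}}\#\Sha(E_k)^r\ll X^{1+r/n}(\log X)^{r(r-1)/2+\theta(r)}\qquad\text{for }0<r\leq1,
\]
and the reverse bound $\gg$ holds for all real $r\geq1$.
\end{thm}

\begin{thm}\label{thm:clt}
Fix $V\in\R$. In each family of Figure \ref{fig}, the number of $k\in\cF^+(X)$ with $L(E_k,1)\neq0$ and
\[
\log L(E_k,1)\geq-\tfrac12\log\log X+V\sqrt{\log\log X}
\]
is at most
\[
\left(\frac1{\sqrt{2\pi}}\int_V^\infty e^{-x^2/2}\,dx+o(1)\right)\#\cF^+(X).
\]
The same bound holds for the number of $k\in\cF^+(X)$ with $L(E_k,1)\neq0$ and
\[
\log\frac{\#\Sha(E_k)}{k^{1/n}}\geq-\left(\tfrac12+d_*\log c_*\right)\log\log X+V\sqrt{(1+d_*\log^2c_*)\log\log X}.
\]
\end{thm}

\begin{example}
For almost all cube-free $k$, if the curve $x^3+y^3=k$ has analytic rank $0$, then its Tate--Shafarevich group has order at most $k^{1/3}(\log k)^{-(1+\log3)/2+o(1)}$.
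\end{example}

\begin{remark}
As in \cite{RS}, the results are one-sided except at $r=1$. We do not prove the lower bound in \eqref{eq:KS} for $r<1$, the upper bound for $r>1$, or the lower bound in Theorem \ref{thm:clt}.
\end{remark}

\subsection{Methods}
Everything is deduced from Theorem \ref{thm:twisted}, an asymptotic formula for the first moment over power free $k$, twisted by a character whose modulus is a small power of $X$. Without the twist it gives a mean value of the shape conjectured by Goldfeld and Viola \cite{GV}.

\subsubsection{The dual sum}
The approximate functional equation writes $L(E_k,1)$ as a sum of length about $k$. If one sums over $k\asymp X$ by Poisson summation, the trivial bound for the non-zero frequencies is $X^{1+\eps}$. These frequencies involve Gauss sums of order $n$, so the theory of Kubota and Patterson gives the small saving that is needed.

The difficulty is the condition that $k$ be power free. If it is detected by M\"obius inversion, the trivial bound for the terms with $d^2\mid k$ is again $X^{1+\eps}$, for \emph{every} $d$. For quadratic twists the large $d$ are removed with Heath-Brown's large sieve. No inequality of that strength is known for our families.

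\subsubsection{Completing the conductor}
We build the sieve into the functional equation. For each $k$ we multiply $L(E_k,s)$ by a Dirichlet polynomial which raises the conductor to a constant times $k^2$, and whose central value is $1$ or $0$ according as $k$ is to be kept or discarded. Correction polynomials which complete the conductor are a familiar device in multiple Dirichlet series \cite{FHL,DT}, and they occur for cubic orders in the sieve of Shankar--S\"odergren--Templier \cite{SST}. We ask for no second functional equation, and this leaves us free to prescribe the central value.

In the resulting formula, the terms with $d^2\mid k$ have length $X/d$. Their trivial bounds add up to $X^{1+\eps}$, and an elementary bilinear estimate then disposes of the large $d$.

\subsubsection{From the first moment to the others}
In \S\ref{sec:moments} we follow the method of \cite{RS} for upper bounds, with a decomposition of the primes like that of Harper \cite{Har}, and the method of Heap and Soundararajan \cite{HS} for lower bounds. Tamagawa numbers are handled by the inequalities of the Brun--Hooley sieve \cite{FH}.

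\section{Notation and conventions}

\subsection{Constants}
Implied constants may depend on $D$, on fixed test functions, and on $\eps$, which denotes an arbitrarily small positive number that may change from line to line. We write $\ee(x)=\exp(2\pi ix)$ and $\wh f(t)=\int f(x)\ee(-tx)\,dx$. A positive integer is \emph{powerful} if no prime divides it exactly once.

\subsection{The CM field}
Let $K=\Q(\mu_n)$, with ring of integers $\cO=\Z[\zeta]$, where $\zeta=i$ or $\zeta = \ee(1/3)$. Let $\Nm$ be the norm, $\eta$ the quadratic character of $K$, and $\leg{\cdot}{\cdot}$ the $n$th power residue symbol. A prime $p\nmid n$ splits if $p\equiv1\pmod n$ and is inert if $p\equiv-1\pmod n$. In both cases
\begin{equation}\label{eq:rational}
\leg{x}{p}=1\qquad\text{for all }x\in\Z\text{ prime to }p.
\end{equation}
Indeed, in the split case the two primes above $p$ give complex conjugate values, and in the inert case $p-1$ divides $(p^2-1)/n$.

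Write $L(s,k)=L(E_k,s+\frac12)=\prod_pL_p(s,k)$ for any integer $k\geq1$. By \cite[Ch.~18]{IR} there is a unitary Hecke character $\psi$ of $K$, unramified outside $6D$, such that $L(s,k)$ is the $L$-function of the product of $\psi$ with the Kummer character $\leg{k}{\cdot}$. It has infinity type $(z/|z|)^{\pm1}$, and $\psi(\ol\fc)=\ol{\psi(\fc)}$ and $\psi((p))=\eta(p)$ for $p\nmid 6D$.

\subsection{The modulus}\label{ssec:modulus}
Fix a sufficiently large power $N_0$ of $6|D|$. In particular, $N_0$ is divisible by $24$ and by the conductor of $\psi$, and for $p\mid N_0$ every element of $\Z_p$ or $\cO\otimes\Z_p$ which is $\equiv1\pmod{N_0}$ is an $n$th power.

We call a function on the elements of $\cO$ prime to $N_0$ \emph{periodic} if it factors through $(\cO/N_0)^\times$ and is bounded by $1$. For example, $\psi((c))$ is $(c/|c|)^{\pm1}$ times a periodic function. By the reciprocity law, for each $c'$ prime to $N_0$ there is a periodic $\phi$ such that
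\begin{equation}\label{eq:recip}
\leg{c}{c'}=\phi(c)\leg{c'}{c}\qquad\text{for all $c$ prime to $N_0c'$}.
\end{equation}

\subsection{Basic families}
Fix a class $\kappa\in(\Z/N_0)^\times$ and $n_0\in\{2,n\}$. The associated \emph{basic family} is
\[
\cS=\{k\geq1:\ k\equiv\kappa \ (\mathrm{mod}\ N_0),\ k\text{ is $n_0$th power free}\}.
\]
For $k\equiv\kappa\pmod{N_0}$ and $p\mid N_0$, neither $E_k/\Q_p$ nor the components above $p$ of its Hecke character depend on $k$. We write $L_0(s)=\prod_{p\mid N_0}L_p(s,k)$.

\subsubsection{Dirichlet characters}
For a prime ideal $\fp\nmid N_0$ put $\chi_\fp(k)=\leg k\fp$. For $\fp\mid N_0$ put $\chi_\fp=1$, and redefine $\psi(\fp)$ to be the value at $\fp$ of the Hecke character of $E_k$, or $0$ if that character is ramified at $\fp$. Extend $\chi_\fc$ and $\psi(\fc)$ multiplicatively to all non-zero ideals. For $k\equiv\kappa\pmod{N_0}$ we then have
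\begin{equation}\label{eq:Lp}
L_p(s,k)=\sum_{\Nm\fc\mid p^\infty}\frac{\psi(\fc)\chi_\fc(k)}{\Nm\fc^s}\qquad\text{unless $v_p(k)$ is a positive multiple of $n$}.
\end{equation}
For $p\nmid N_0$, this formula and the rule $L_p(s,p^nk)=L_p(s,k)$ define $L_p(s,k)$ for all non-zero $k\in\Z_p$.

If $p\nmid N_0$ splits as $\fp\ol\fp$, then $\chi_\fp$ is a Dirichlet character modulo $p$ of exact order $n$, and $\chi_{\ol\fp}=\ol{\chi_\fp}\neq\chi_\fp$. We call an ideal $\fd$ \emph{simple} if $\Nm\fd$ is squarefree and prime to $N_0$. In that case $\chi_\fd$ is primitive of conductor $\Nm\fd$, and it determines $\fd$.

\part{Tools}

\section{Character sums}

The results of this section are variants of known ones; compare \cite{HBP,BY,GZ} for $n=3,4$. We need them for $n=6$ as well, but only with unspecified exponents.

\subsection{Gauss sums over $K$}
For $\lambda,c\in\cO$ with $\lambda\neq0$ and $c$ prime to $N_0$, define
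\[
g(\lambda,c)=\frac1{\sqrt{\Nm c}}\sum_{x\bmod c}\leg xc\,\ee\left(\tr\frac{\lambda x}{c(\zeta-\ol\zeta)}\right).
\]
The following properties are elementary.
\begin{enumerate}
\item[(G1)] $g(\lambda\lambda',c)=\ol{\leg{\lambda'}c}g(\lambda,c)$ if $(\lambda',c)=1$.
\item[(G2)] $g(\lambda,c'c)=\leg{c}{c'}\leg{c'}{c}g(\lambda,c')g(\lambda,c)$ if $(c,c')=1$. By \eqref{eq:recip} and (G1), this equals $\phi(c)g(\lambda,c')g(\lambda c'^{\,n-2},c)$ for a periodic $\phi$ depending on $c'$.
\item[(G3)] Let $\pi$ be prime, $j=v_\pi(\lambda)$ and $i\geq1$. Then $g(\lambda,\pi^i)=0$ unless $i=j+1$, or $i\leq j$ and $n\mid i$. In all cases $|g(\lambda,\pi^i)|\leq\Nm\pi^{j/2}$.
\end{enumerate}

We use one result from the theory of metaplectic Eisenstein series. It is a weak form of the continuation and convexity bound for Kubota's series, whose only possible pole in $\re s>\frac12$ is at $\frac12+\frac1n$.

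\begin{thm}[{\cite[\S II.3]{KP}, \cite[Lemma, p.~200]{Pat}}]\label{thm:kubota}
Let $\phi$ be periodic and $a=\pm1$. The series
\[
\sum_{(c,N_0)=1}\phi(c)\left(\frac c{|c|}\right)^a\frac{g(\lambda,c)}{\Nm c^s}\qquad(\re s>1)
\]
continues holomorphically to $\re s>5/6$. There is a constant $A$ such that it is $\ll(\Nm\lambda\,(1+|s|))^A$ for $\re s\geq9/10$.
\end{thm}

\begin{prop}\label{prop:gauss}
There are $\rho\in(0,1)$ and $A>0$ with the following property. Let $q$ be a positive integer divisible by $N_0$ and by every prime of $\cO$ dividing $\lambda$. Then, for $\phi$ periodic and $a=\pm1$,
\[
\sum_{\substack{\Nm c\leq x,\ (c,q)=1\\ \Nm c\ \mathrm{squarefree}}}\phi(c)\left(\frac c{|c|}\right)^ag(\lambda,c)\ll x^{1-\rho}(q\Nm\lambda)^A.
\]
\end{prop}

\begin{proof}
We let $A$ increase during the proof. For a squarefree ideal $\fq$ prime to $N_0$, put
\[
G_\fq(\lambda,\phi;x)=\sum_{\Nm c\leq x,\ (c,N_0\fq)=1}\phi(c)(c/|c|)^ag(\lambda,c).
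\]

First take $\fq=(1)$. Since $|g(\lambda,c)|\leq\Nm\lambda^{1/2}$, smoothing the cutoff over an interval of length $x^{1-\rho}$ costs $O(\Nm\lambda^{1/2}x^{1-\rho})$ for $\rho\leq\frac12$. By Mellin inversion and Theorem \ref{thm:kubota}, the smoothed sum is $\ll\Nm\lambda^Ax^{9/10+O(\rho)}$. Hence $G_{(1)}(\lambda,\phi;x)\ll\Nm\lambda^Ax^{1-\rho}$ for some $0<\rho\leq\frac12$.

Next fix $\fq$, $\lambda$ and $x_0$. Let $\mathcal R$ be the finite set of elements obtained from $\lambda$ by replacing the exponent of each prime $\pi\mid\fq$ by a number in $\{0,\dots,n-1\}$. For $\fq'\mid\fq$ let $B(\fq')<\infty$ be the supremum of $x^{\rho-1}|G_{\fq'}(\lambda_1,\phi;x)|$ over $\lambda_1\in\mathcal R$, periodic $\phi$ and $0<x\leq x_0$. Let $\pi$ divide $\fq/\fq'$ and put $j=v_\pi(\lambda_1)<n$. By (G3), only those $c$ with $v_\pi(c)\in\{0,j+1\}$ contribute to $G_{\fq'}$. So (G1) and (G2) give
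\[
G_{\fq'}(\lambda_1,\phi;x)=G_{\fq'\pi}(\lambda_1,\phi;x)+\vartheta\, G_{\fq'\pi}(\lambda_2,\phi';x/\Nm\pi^{j+1}),
\]
with $\lambda_2\in\mathcal R$, $\phi'$ periodic and $|\vartheta|\leq\Nm\pi^{j/2}$. As $\Nm\pi^{j/2-(j+1)(1-\rho)}\leq5^{-1/2}<\frac12$, we obtain $B(\fq'\pi)\leq B(\fq')+\frac12B(\fq'\pi)$, that is, $B(\fq'\pi)\leq2B(\fq')$. By (G1), the sum $G_\fq(\lambda,\phi;x)$ only depends on the exponents of the primes $\pi\mid\fq$ in $\lambda$ modulo $n$. Therefore
\begin{equation}\label{eq:Gq}
G_\fq(\lambda,\phi;x)\ll x^{1-\rho}(\Nm\fq\,\Nm\lambda)^A.
\end{equation}

Finally, if $(c,q)=1$ then $|g(\lambda,c)|\leq1$, and $g(\lambda,c)=0$ unless $c$ is squarefree. A squarefree $c$ prime to $N_0$ has squarefree norm if and only if no rational integer $f>1$ divides it. Detect this condition by M\"obius inversion. The terms with $f>F$ contribute $O(x/F)$. For $f\leq F$ write $c=fc_1$, where we may assume $(f,c_1)=1$. By (G2) and \eqref{eq:Gq} these terms contribute $O(x^{1-\rho}(Fq\Nm\lambda)^A)$. Take $F$ to be a small power of $x$ and decrease $\rho$.
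\end{proof}

\subsection{Gauss sums over $\Q$}
Let $\tau(\chi)$ denote the usual Gauss sum of a Dirichlet character.

\begin{lemma}\label{lem:tau}
There is a periodic function $\phi$ such that $\tau(\chi_{(d)})=\phi(d)\sqrt{\Nm d}\,g(1,d)$ whenever $(d)\neq(1)$ is simple.
\end{lemma}

\begin{proof}
Write $d=x+y\zeta$. Then $x,y$ are non-zero and coprime, and so $(y,\Nm d)=1$. We have $\Z/\Nm d\cong\cO/d$ and $\tr\big(1/(d(\zeta-\ol\zeta))\big)=-y/\Nm d$. It follows that
\[
\tau(\chi_{(d)})=\leg{-y}{d}\sqrt{\Nm d}\,g(1,d).
\]
The symbol $\leg{-1}d$ is periodic. To treat $\leg yd$, apply the product formula to the Hilbert symbols $(y,d)_v$ of order $n$. The places dividing $d$ contribute $\leg yd^{\pm1}$. For a prime $p\mid y$ with $p\geq5$, the places above $p$ contribute a power of $\leg dp=\leg xp$, which is $1$ by \eqref{eq:rational}. It therefore suffices to show that $(y,d)_v$ only depends on $d$ modulo $N_0$, where $v$ is the unique place above $p=2$ or $p=3$.

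We claim that $(y,x)_v=1$. Complex conjugation fixes $x$, $y$ and $v$ and inverts $\mu_n$, so $(y,x)_v=\pm1$. This settles $n=3$. For $n=6$, the cube of the symbol is the quadratic Hilbert symbol over $K_v$, which equals $(y,x^2)_{\Q_p}=1$. For $n=4$, the places above any odd prime contribute $1$ in total by \eqref{eq:rational}, and the product formula gives the claim at $2$.

Choose $t\geq1$ so that $1+p^t\cO_v$ consists of $n$th powers. If $p^t\mid y$, then $d/x$ is an $n$th power in $K_v$, and $(y,d)_v=(y,x)_v=1$. If $p^t\nmid y$, then $d$ modulo $p^{2t}$ determines both $y$ and $d$ up to $n$th powers. As we may assume $p^{2t}\mid N_0$, the lemma follows.
\end{proof}

\subsection{A bilinear estimate}
The proof below lengthens one variable by H\"older's inequality, as in \cite[\S21]{FI}.

\begin{lemma}\label{lem:bilinear}
Let $H,x\geq1$, and let $\alpha$ be supported on simple ideals with $|\alpha|\leq1$. Then
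\[
\sum_{0<|h|\leq H}\Big|\sum_{\Nm\fd\leq x}\alpha(\fd)\ol{\chi_\fd(h)}\Big|\ll(Hx)^{1+\eps}\big(H^{-1/12}+x^{-1/12}\big).
\]
\end{lemma}

\begin{proof}
Absorbing $\chi_\fd(-1)$ into $\alpha$, we may restrict to $h>0$; call the resulting sum $\Sigma$. We may assume $x\geq2$ and $H\geq x^\eps$, as otherwise the trivial bound suffices. Let $m\ll1$ be the least positive integer with $H^m\geq x^3$. For suitable $|\beta(h)|\leq1$, H\"older's inequality gives
\[
\Sigma^m\ll x^{m-1}\sum_\fd\Big|\sum_{h\leq H}\beta(h)\chi_\fd(h)\Big|^m=x^{m-1}\sum_{h\leq H^m}\beta_m(h)\sum_\fd\alpha'(\fd)\chi_\fd(h),
\]
where $\fd$ runs over simple ideals of norm at most $x$, $\beta_m(h)\ll H^\eps$ and $|\alpha'|\leq1$. For $\fd\neq\fd'$ the character $\chi_\fd\ol{\chi_{\fd'}}$ is non-principal, so its sum over any interval is at most $x^2$ in absolute value. By the Cauchy--Schwarz inequality,
\[
\Sigma^m\ll x^{m-1}H^{m/2+\eps}(H^mx+x^4)^{1/2}\ll H^{m+\eps}x^{m-1/2}.
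\]
Thus $\Sigma\ll H^{1+\eps}x^{1-1/(2m)}$. This suffices if $m=1$. If $m\geq2$, then $H^{m/2}\leq H^{m-1}<x^3$, so $x^{-1/(2m)}\leq H^{-1/12}$.
\end{proof}

\section{Completing the conductor}\label{sec:complete}

In this section $k$ is any positive integer congruent to $\kappa$ modulo $N_0$, not necessarily power free.

\subsection{Conductors and root numbers}
Let $p\nmid N_0$ and $j=v_p(k)$. If $n\mid j$ then $E_k$ has good reduction at $p$. Otherwise it has additive, potentially good reduction, with conductor exponent $2$. By Rohrlich \cite[Prop.~2]{Roh} its local root number is the Legendre symbol
\[
w_p(j)=1,\ \leg{-1}p_2,\ \leg{-3}p_2,\ \leg{-2}p_2,\ \leg{-1}p_2\qquad\text{for}\qquad\frac n{\gcd(n,j)}=1,\ 2,\ 3,\ 4,\ 6.
\]
In particular $\prod_{p^j\|k}w_p(1)^j$ only depends on $k$ modulo $24$. Put $w_{p,j}=w_p(j)w_p(1)^j$. Then the root number of $E_k$ is
\begin{equation}\label{eq:root}
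w(E_k)=w_0\prod_{p^j\|k}w_{p,j},\qquad\text{where}\quad w_{p,0}=w_{p,1}=1,\quad w_{p,2}=\eta(p),
\end{equation}
and where $w_0=\pm1$ only depends on $D$ and $\kappa$.

Put $j^*=j$ if $n\mid j$, and $j^*=j-1$ otherwise. The product of the bad primes dividing $k$ is $q_k=k/\prod_{p^j\|k}p^{j^*}$. So there is a constant $Q>0$, depending only on $D$ and $\kappa$, such that the entire function $\Lambda(s,k)=(Qq_k)^{s-1/2}\Gamma(s+\frac12)L(s,k)$ satisfies
\begin{equation}\label{eq:FE}
\Lambda(s,k)=w(E_k)\Lambda(1-s,k).
\end{equation}

\subsection{Correction polynomials}

\begin{defn}
For $p\nmid N_0$ and $j\geq2$, put $a^+_{p,j}=\mathbf 1_{j<n_0}-1-w_{p,j}$ and $a^-_{p,j}=w_{p,j}a^+_{p,j}$. Define
\[
\Pi^\pm_{p,j}(z)=1+a^\pm_{p,j}z^{j^*}+w_{p,j}z^{2j^*},\qquad
\cL^\pm(s,k)=L(s,k)\prod_{p^j\|k,\ j\geq2}\Pi^\pm_{p,j}(p^{1/2-s}).
\]
We write $\cL_p^\pm(s,k)$ for the Euler factor of $\cL^\pm(s,k)$ at $p$.
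\end{defn}

Note that $j^*\geq1$ and $|a^\pm_{p,j}|\leq2$. Directly from the definition,
\begin{equation}\label{eq:Pi}
\Pi^+_{p,j}(1)=\mathbf 1_{j<n_0},\qquad\Pi^-_{p,j}(1)=w_{p,j}\mathbf 1_{j<n_0},\qquad z^{-j^*}\Pi^+_{p,j}(z)=w_{p,j}z^{j^*}\Pi^-_{p,j}(1/z).
\end{equation}

\begin{prop}\label{prop:afe}
We have $\mathbf 1_\cS(k)L(E_k,1)=I^+(k)+w_0I^-(k)$, where
\[
I^\pm(k)=\frac1{2\pi i}\int_{\re u=2}\cL^\pm(\tfrac12+u,k)(Qk)^u\Gamma(u)\,du.
\]
\end{prop}

\begin{proof}
Put $\Lambda^\pm(s)=(Qk)^{s-1/2}\Gamma(s+\frac12)\cL^\pm(s,k)$. With $z_p=p^{1/2-s}$, this equals $\Lambda(s,k)\prod z_p^{-j^*}\Pi_{p,j}^\pm(z_p)$. Hence \eqref{eq:root}, \eqref{eq:FE} and \eqref{eq:Pi} give $\Lambda^+(s)=w_0\Lambda^-(1-s)$ and $\Lambda^+(\frac12)=\mathbf 1_\cS(k)L(E_k,1)$. The integrand of $I^\pm(k)$ is $\Lambda^\pm(\frac12+u)/u$. Move the contour of $I^+(k)$ to $\re u=-2$ and replace $u$ by $-u$.
\end{proof}

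\subsection{Expansion}
The sum in \eqref{eq:Lp} equals $1$ whenever $p\mid k$. So for $p\nmid N_0$,
\begin{equation}\label{eq:local}
\cL^\pm_p(s,k)=\sum_{\Nm\fc\mid p^\infty}\frac{\psi(\fc)\chi_\fc(k)}{\Nm\fc^s}+\sum_{j\geq2}\mathbf 1_{v_p(k)=j}\Big(L_p(s,k)\Pi^\pm_{p,j}(p^{1/2-s})-1\Big).
\end{equation}
From now on $b$ denotes a powerful integer prime to $N_0$, and $b_1$ is the product of the $p^j\|b$ with $n\nmid j$. Define $\gamma^\pm(b,m)$ by
\[
\prod_{p^j\|b}\Pi^\pm_{p,j}(p^{1/2-s})=\sum_m\gamma^\pm(b,m)m^{1/2-s},\qquad\text{so that}\qquad\sum_m|\gamma^\pm(b,m)|\ll b^\eps.
\]
We write $b\|k$ if $b\mid k$ and $(b,k/b)=1$. In that case, for $p\mid b$ the factor $L_p(s,k)$ is the sum in \eqref{eq:Lp} with $b_1k/b$ in place of $k$. For $p\nmid b$, making this substitution in the sum does not change it, because $b/b_1$ is an $n$th power.

Multiply out \eqref{eq:local} over all $p$, letting $b$ record the prime powers at which the second term is chosen. The subtraction of $1$ in that term forces each $p\mid b$ to divide $m\Nm\fc$. Evaluating the integral in Proposition \ref{prop:afe} termwise, we obtain
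\begin{equation}\label{eq:expansion}
I^\pm(k)=\sum_{b\|k}\ \sum_{\substack{m,\fc\\ \rad(b)\mid m\Nm\fc}}\gamma^\pm(b,m)\frac{\psi(\fc)\chi_\fc(b_1k/b)}{\sqrt{\Nm\fc}}\exp\left(-\frac{m\Nm\fc}{Qk}\right).
\end{equation}

\part{Moments}

\section{The twisted first moment}

\subsection{Setup}
Fix a smooth function $\Phi$ supported in $[\frac12,4]$. For $p\nmid N_0$ let $\Omega_p=\{k\in\Z_p:v_p(k)<n_0\}$, and define functions on $\Omega_p$ by $w_p^+(k)=1$ and $w_p^-(k)=w_{p,v_p(k)}$. For an ideal $\fl$ prime to $N_0$, with $p$-parts $\fl_p$, put
\begin{equation}\label{eq:singular}
\mathfrak S^\pm(\fl)=\frac{L_0(\frac12)}{N_0}\lim_{y\to\infty}\prod_{p\leq y,\ p\nmid N_0}\int_{\Omega_p}w^\pm_p(k)L_p(\tfrac12,k)\chi_{\fl_p}(k)\,dk,
\end{equation}
where $\Z_p$ has volume $1$.

\begin{thm}\label{thm:twisted}
The limits \eqref{eq:singular} exist, and $\mathfrak S^+((1))>0$. There is $\delta>0$ such that, uniformly for $\Nm\fl\leq X^\delta$,
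\[
\sum_{k\in\cS}L(E_k,1)\chi_\fl(k)\Phi(k/X)=X\wh\Phi(0)\big(\mathfrak S^+(\fl)+w_0\mathfrak S^-(\fl)\big)+O(X^{1-\delta}).
\]
\end{thm}

By Proposition \ref{prop:afe}, it suffices to evaluate the sum of $I^\pm(k)\chi_\fl(k)\Phi(k/X)$ over all $k\equiv\kappa\pmod{N_0}$. We fix a sign and drop it from the notation, and we assume $\Nm\fl\leq X$. By \eqref{eq:expansion} the sum equals
\begin{equation}\label{eq:sum}
\sum_{b\leq4X}\ \sum_{\substack{m,\fc\\ \rad(b)\mid m\Nm\fc}}\gamma(b,m)\frac{\psi(\fc)}{\sqrt{\Nm\fc}}\sum_{k\geq 1}f_{b,\fc}(k)\Phi(k/X)\exp\left(-\frac{m\Nm\fc}{Qk}\right),
\end{equation}
where
\[
f_{b,\fc}(k)=\mathbf 1_{k\equiv\kappa\ (N_0)}\,\mathbf 1_{b\|k}\,\chi_\fl(k)\chi_\fc(b_1k/b).
\]
The function $f_{b,\fc}$ has a finite period; let $\langle f_{b,\fc}\rangle$ be its mean value. We apply Poisson summation to the sum over $k$, and treat the zero frequency and the other frequencies separately.

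Given $b$, call an ideal $\fa$ \emph{degenerate} if every prime dividing $\Nm\fa$ exactly once divides $N_0b\Nm\fl$. Every ideal factors uniquely as
\begin{equation}\label{eq:factor}
\fc=\fa\fd,\qquad\fa\text{ degenerate},\quad\fd\text{ simple},\quad(\Nm\fd,q_0)=1,\quad\text{where }q_0=N_0b\,\Nm\fl\,\Nm\fa.
\end{equation}

\subsection{Zero frequency}
This is the expression obtained from \eqref{eq:sum} on replacing $f_{b,\fc}$ by its mean and the sum over $k$ by an integral.

\subsubsection{Extending the sum over $b$}
We have $|\langle f_{b,\fc}\rangle|\leq1/b$. Moreover $\langle f_{b,\fc}\rangle=0$ unless $\fc$ is degenerate, since $\chi_\fd$ is non-principal for $\fd\neq(1)$. The sum of $\Nm\fc^{-1/2-\eps}$ over degenerate $\fc$ is $\ll(b\Nm\fl)^\eps$. So we may drop the condition $b\leq4X$ at a cost of
\[
\ll X^{1+\eps}\sum_{b>4X}b^{-1+\eps}\ll X^{1/2+\eps}.
\]
The zero frequency then becomes
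\begin{equation}\label{eq:zero}
\int_0^\infty\Phi(x/X)\frac1{2\pi i}\int_{\re u=2}Z(\tfrac12+u)(Qx)^u\Gamma(u)\,du\,dx,
\end{equation}
where $Z(s)=\sum\gamma(b,m)m^{1/2-s}\psi(\fc)\Nm\fc^{-s}\langle f_{b,\fc}\rangle$, summed over all $(b,m,\fc)$ with $\rad(b)\mid m\Nm\fc$. This series converges absolutely for $\re s>1$.

\subsubsection{The Euler product}
Each term of $Z(s)$ is the mean of a product of terms from \eqref{eq:local}, multiplied by $\mathbf 1_{k\equiv\kappa}\chi_\fl(k)$. By the Chinese remainder theorem,
\[
Z(s)=\frac{L_0(s)}{N_0}\prod_{p\nmid N_0}Z_p(s),\qquad Z_p(s)=\int_{\Z_p}\cL_p(s,k)\chi_{\fl_p}(k)\,dk.
\]
Let $\re s\geq2/5$. Then $L_p(s,k)\ll1$ and $\Pi_{p,j}(p^{1/2-s})\ll p^{j/5}$. So the region $v_p(k)\geq2$ contributes $O(p^{-8/5})$ to $Z_p(s)$, and $Z_p(s)$ is holomorphic and bounded.

Suppose also that $p\nmid\Nm\fl$. The region $v_p(k)=1$ contributes $p^{-1}-p^{-2}$. The average of $L_p(s,k)$ over $\Z_p^\times$ is $1+\eta(p)p^{-2s}+O(p^{-6/5})$. For inert $p$ this follows from \eqref{eq:rational}. For split $p$ it holds because $\chi_\fp^i\chi_{\ol\fp}^{i'}$ has mean zero unless $n\mid i-i'$, and $n\geq3$. Thus
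\[
Z_p(s)=1+\eta(p)p^{-2s}+O(p^{-6/5}).
\]
It follows that $Z(s)$ is the product of $L(2s,\eta)$ and an absolutely convergent Euler product, which is $\ll\Nm\fl^\eps$ for $\re s\geq2/5$.

\subsubsection{Summary}
The Euler product for $L(1,\eta)$ converges when the primes are ordered by size. Together with \eqref{eq:Pi}, this shows that the limit \eqref{eq:singular} exists and equals $Z(\frac12)$. For the sign $+$ and $\fl=(1)$ all Euler factors are positive, and $L(1,\eta)>0$, so $\mathfrak S^+((1))>0$. Moving the contour in \eqref{eq:zero} to $\re u=-1/10$, we find that the zero frequency contributes
\begin{equation}\label{eq:main}
X\wh\Phi(0)\mathfrak S(\fl)+O(X^{9/10+\eps}).
\end{equation}

\subsection{Non-zero frequencies}
We write $\sum'$ for a sum over $\Z$ with its zero frequency removed. Use the factorization \eqref{eq:factor}, and put $R=m\Nm\fa$. Note that $\rad(b)\mid R$. The non-zero frequencies in \eqref{eq:sum} contribute
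\[
\sum_{(b,m,\fa)}\gamma(b,m)\,\mathcal E(b,m,\fa),
\]
where $\mathcal E(b,m,\fa)$ denotes the remaining sum over $\fd$ and $k$, including the factor $\psi(\fa\fd)/\sqrt{\Nm\fa\Nm\fd}$.

Split the sum over $\fd$ by a smooth partition of unity into ranges $\Nm\fd\asymp C$, with $C\geq1$ a power of $2$. Because of the exponential factor, all the ranges with $RC>X^{1+\eps}$ together contribute $O(1)$. We discard them, so that from now on
\begin{equation}\label{eq:range}
b\leq4X,\qquad C\leq X^{1+\eps}/R.
\end{equation}

\begin{prop}\label{prop:E}
There are $\rho,A>0$ such that
\begin{align}
\mathcal E(b,m,\fa)&\ll X^{1+\eps}\,\Nm\fl^{1/2}\,R^{-1}(R/b)^{1/12},\label{eq:E1}\\
\mathcal E(b,m,\fa)&\ll X^{1-\rho+\eps}(Rb\,\Nm\fl)^A.\label{eq:E2}
\end{align}
\end{prop}

The proof occupies the next three paragraphs.

\subsubsection{Poisson summation}
Write $k=bk'$, and detect the condition $bk'\equiv\kappa$ with characters $\xi_0$ modulo $N_0$. The function
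\[
k'\mapsto\xi_0(k')\mathbf 1_{(k',b)=1}\chi_{\fl\fa}(k')
\]
is a Dirichlet character modulo $q_0$. It is induced by a primitive character $\xi$ whose conductor $q$ divides $N_0\Nm\fl\,\Nm\fa$. Remove the condition $(k',q_0)=1$ by M\"obius inversion over $f\mid q_0$. We find that $\mathcal E(b,m,\fa)$ is a combination, with coefficients $O(\Nm\fa^{-1/2})$, of $O(X^\eps)$ sums
\[
U=\sum_\fd\frac{\psi(\fd)\chi_\fd(b_1f)}{\sqrt{\Nm\fd}}\sideset{}{'}\sum_{k}\xi(k)\chi_\fd(k)\,W\!\left(\frac kM,\frac{\Nm\fd}C\right),\qquad M=\frac X{bf}.
\]
Here $\fd$ runs over simple ideals with norm prime to $q_0$. The weight $W(x,y)$ is $\Phi(x)\exp(-RCy/(QXx))$ times a bump function of $y$. It is supported in $[\frac12,4]^2$, and each of its derivatives is bounded uniformly in all parameters.

The character $\chi=\xi\chi_\fd$ is primitive modulo $q\Nm\fd$, so the inner sum equals
\[
\frac{M\tau(\chi)}{q\Nm\fd}\sum_{h\neq0}\ol{\chi(h)}\,\wh W\!\left(\frac{hM}{q\Nm\fd},\frac{\Nm\fd}C\right),\qquad\tau(\chi)=\tau(\xi)\tau(\chi_\fd)\xi(\Nm\fd)\chi_\fd(q),
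\]
with the Fourier transform taken in the first variable. Put $H=qC/M$ and
\[
S(h,x)=\sum_{\Nm\fd\leq x}\alpha(\fd)\ol{\chi_\fd(h)},\qquad\alpha(\fd)=\psi(\fd)\chi_\fd(b_1fq)\xi(\Nm\fd)\frac{\tau(\chi_\fd)}{\sqrt{\Nm\fd}}.
\]
Then $|\alpha|\leq1$. For any fixed $B$, the derivative of $y\mapsto y^{-1}\wh W(h/(Hy),y)$ is $\ll(1+|h|/H)^{-B}$. Partial summation therefore gives
\begin{equation}\label{eq:U}
U\ll\frac{\sqrt q}H\int_{1/2}^4\sum_{h\neq0}\left(1+\frac{|h|}H\right)^{-B}|S(h,Cy)|\,dy.
\end{equation}

\subsubsection{The bilinear bound}
If $H\geq1$, apply Lemma \ref{lem:bilinear} to the ranges $|h|\leq2^iH$ in \eqref{eq:U}. This gives
\[
U\ll X^\eps\sqrt q\,C\big(H^{-1/12}+C^{-1/12}\big).
\]
If $H<1$, the same bound follows from $S(h,x)\ll x$. Now $H\geq bC/X$, and also $C\geq bC/(4X)$. Hence, using \eqref{eq:range},
\[
U\ll X^\eps\sqrt q\,C^{11/12}(X/b)^{1/12}\ll X^{1+\eps}\sqrt q\,R^{-1}(R/b)^{1/12}.
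\]
Since $q\ll\Nm\fl\,\Nm\fa$, this proves \eqref{eq:E1}.

\subsubsection{The Gauss sum bound}
We rewrite $S(h,x)$ as a sum over the generators $d$ of the ideals $\fd$; only those with $(d,q_0h)=1$ contribute. Let $\mu$ generate the prime-to-$N_0$ part of $\fl\fa$. Then
\[
\xi(\Nm d)=\xi_0(\Nm d)\leg d\mu\leg{\ol d}\mu=\xi_0(\Nm d)\leg d\mu\ol{\leg d{\ol\mu}}.
\]
By \eqref{eq:recip}, this is a periodic function times $\leg{\mu\ol\mu^{\,n-1}}d$. So by Lemma \ref{lem:tau} and (G1), for $\fd\neq(1)$,
\[
\alpha(\fd)\ol{\chi_\fd(h)}=\phi(d)\left(\frac d{|d|}\right)^{\pm1}g(\lambda,d),\qquad\lambda=h\,\big(b_1fq\,\mu\ol\mu^{\,n-1}\big)^{n-1},
\]
with $\phi$ periodic. Every prime dividing $\lambda$ divides $q_0h$, and $\Nm\lambda\leq(q_0|h|)^{O(1)}$. Proposition \ref{prop:gauss} gives $S(h,x)\ll x^{1-\rho}(q_0|h|)^A$, after increasing $A$. Taking $B=A+2$ in \eqref{eq:U}, we get
\[
U\ll\sqrt q\,C^{1-\rho}\big(q_0(1+H)\big)^A.
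\]
By \eqref{eq:range} we have $H\leq X^\eps q_0^3$, and $q_0\ll Rb\,\Nm\fl$. This proves \eqref{eq:E2}, and with it Proposition \ref{prop:E}.

\subsection{Conclusion}
Put $\sigma=1/48$.

\begin{lemma}\label{lem:rankin}
Summing over all triples $(b,m,\fa)$ with $\fa$ degenerate and $\rad(b)\mid R$, we have
\[
\sum|\gamma(b,m)|\,R^{-1+5\sigma}b^{-3\sigma}\ll\Nm\fl^\eps.
\]
\end{lemma}

\begin{proof}
The sum is an Euler product, whose factors at $p\mid N_0\Nm\fl$ are bounded. Let $p\nmid N_0\Nm\fl$. If $p\nmid b$, then $p\nmid m$ and the $p$-part of $\Nm\fa$ is either $1$ or at least $p^2$. These terms give $1+O(p^{-3/2})$. If $p^j\|b$ with $j\geq2$, then $p\mid R$. These terms give
\[
\ll p^{-1+5\sigma}\sum_{j\geq2}p^{-3\sigma j}\ll p^{-1-\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $Y\geq1$. If $Rb>Y$, then $R^{-1}(R/b)^{1/12}\leq Y^{-\sigma}R^{-1+5\sigma}b^{-3\sigma}$. By \eqref{eq:E1} and Lemma \ref{lem:rankin}, these triples contribute $O(X^{1+\eps}\Nm\fl\,Y^{-\sigma})$. There are $O(Y^3)$ triples with $Rb\leq Y$, and by \eqref{eq:E2} they contribute $O(X^{1-\rho+\eps}(Y\Nm\fl)^{A+4})$. Take $Y=X^{\rho/(2A+8)}$. For $\delta$ small enough and $\Nm\fl\leq X^\delta$, both contributions are $O(X^{1-\delta})$. Adding \eqref{eq:main} completes the proof.
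\end{proof}

\section{Moments and distribution}\label{sec:moments}

\subsection{Setup}

\subsubsection{Tamagawa numbers}
Let $\mathcal T$ be the set of primes $p\nmid6D$, subject when $n=3$ to the condition that $D$ be a square modulo $p$. It has density $d_*$. Put $c_p=c_*$ for $p\in\mathcal T$ and $c_p=1$ otherwise, and let $t(k)=\prod_{p\mid k}c_p$.

Let $k\in\cF$, and let $p\mid k$ with $p\nmid6D$. By Tate's algorithm \cite[IV.9]{Sil}, the Tamagawa number of $E_k$ at $p$ is at least $c_p$, with equality if $p\|k$. Indeed, for $n=3$ the type is IV or IV$^*$, for $n=4$ it is III, I$_0^*$ or III$^*$ and there is a rational $2$-torsion point, and for $n=6$ and $p\|k$ it is II. All Tamagawa numbers of $E_k$ are at most $4$, its torsion is bounded, and its real period is $\asymp k^{-1/n}$.

For a CM curve over $\Q$ with $L(E,1)\neq0$, the groups $E(\Q)$ and $\Sha(E)$ are finite and the Birch and Swinnerton-Dyer formula holds \cite{BF}. Consequently
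\begin{equation}\label{eq:bsd}
\#\Sha(E_k)\ll k^{1/n}L(E_k,1)/t(k)\qquad\text{if $k\in\cF$ and }L(E_k,1)\neq0.
\end{equation}
The two sides have the same order when $k$ is a fixed integer times a squarefree integer.

\subsubsection{Reduction to basic families}\label{sssec:reduce}
For fixed $k_1$, the curves $E_{k_1k}$ form the family of Figure \ref{fig} with $D$ replaced by $Dk_1$, or by $Dk_1^2$ if $n=3$. This replacement changes $\mathcal T$ by a finite set. Below, $k_1\cS$ always refers to a basic family $\cS$ for the new value of $D$.
\begin{enumerate}
\item Letting $k_1$ be the part of $k$ supported on the primes dividing $6D$, we see that $\cF$ is a finite disjoint union of sets $k_1\cS$ with $n_0=n$.
\item Including the powerful part of $k$ in $k_1$ as well, we see that $\cF$ is a countable disjoint union of sets $k_1\cS$ with $n_0=2$. The sum of $1/k_1$ over the possible $k_1$ converges. So finitely many of these sets cover $\cF$ up to a set of arbitrarily small upper density.
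\item By \eqref{eq:root}, the root number is constant on each set in (2). It equals $+1$ on at least one of them, because $w(E_{p^2})=-w(E_1)$ for any prime $p\equiv-1\pmod{N_0}$. In particular $\#\cF^+(X)\gg X$.
\end{enumerate}

Theorems \ref{thm:moments}, \ref{thm:sha} and \ref{thm:clt} will follow from two statements about a basic family $\cS$. We abbreviate $L_k=L(E_k,1)$. From now on $0\leq\Phi\leq1$, and $\Phi=1$ on $[1,2]$.

\begin{prop}\label{prop:moments}
Let $\beta\geq0$. For $0<r\leq1$,
\[
\sum_{k\in\cS}L_k^r\,t(k)^{-\beta}\Phi(k/X)\ll X(\log X)^{r(r-1)/2+\theta(\beta)}.
\]
If $n_0=2$ and $w_0=1$, then the reverse bound holds for $r\geq1$.
\end{prop}

\begin{prop}\label{prop:clt}
Let $\beta\geq0$ and $V\in\R$. The proportion of $k\in\cS\cap[X,2X]$ with $L_k\neq0$ and
\[
\log\big(L_kt(k)^{-\beta}\big)\geq-\left(\tfrac12+\beta d_*\log c_*\right)\log\log X+V\sqrt{(1+\beta^2d_*\log^2c_*)\log\log X}
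\]
is at most $(2\pi)^{-1/2}\int_V^\infty e^{-x^2/2}dx+o(1)$.
\end{prop}

\subsection{The random model}
Let $\Omega=\prod_{p\nmid N_0}\Omega_p$. For $\nu\in\{0,1\}$, let $\EE_\nu$ be expectation for the product of the probability measures on the $\Omega_p$ which are proportional to $L_p(\frac12,k)^\nu\,dk$.

\subsubsection{Short functions}
We may assume $\delta\leq\frac14$ in Theorem \ref{thm:twisted}. Call a real function on $\Omega$ \emph{short} if it has the form $\sum_\fl a_\fl\chi_\fl$, with $\fl$ prime to $N_0$, $\Nm\fl\leq X^\delta$ and $\sum|a_\fl|\leq X^{\delta/2}$.

\begin{lemma}\label{lem:model}
There are constants $C_0,C_1>0$ such that the following hold for every short function $F$.
\begin{enumerate}
\item We have $\sum_{k\in\cS}F(k)\Phi(k/X)=C_0X\wh\Phi(0)\EE_0F+O(X^{1-\delta/2})$. This also holds with the indicator function of $[1,2]$ in place of $\Phi$.
\item If $F\geq0$ on $\Omega$, then $\sum_{k\in\cS}L_kF(k)\Phi(k/X)\leq C_1X\EE_1F+O(X^{1-\delta/2})$. Equality holds if $n_0=2$ and $w_0=1$.
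\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $F=\chi_\fl$, and detect the power free condition by M\"obius inversion over $f^{n_0}\mid k$, where $(f,N_0)=1$ and $f\leq(4X)^{1/n_0}$. For each $f$, the summand has period $N_0\Nm\fl$ in $k/f^{n_0}$, so replacing it by its mean costs $O(\Nm\fl)$. Completing the sum over $f$ gives the main term, with total error $O(X^{1/2}\Nm\fl)$. Now sum over $\fl$.

(2) Extend $\mathfrak S^\pm$ linearly to short functions. By \eqref{eq:singular} we have $\mathfrak S^+(F)=\mathfrak S^+((1))\EE_1F$. If $F\geq0$, then $|\mathfrak S^-(F)|\leq\mathfrak S^+(F)$, since $|w_p^-|=1$. If $n_0=2$, then $w_p^-=1$ and $\mathfrak S^-=\mathfrak S^+$. Apply Theorem \ref{thm:twisted}.
\end{proof}

\subsubsection{Local variables}
For $p\nmid N_0$ define real functions on $\Omega_p$ by
\[
P_p=\frac1{\sqrt p}\sum_{\Nm\fp=p}\psi(\fp)\chi_\fp,\qquad T_p=(\log c_p)(1-\chi_{(p)})=(\log c_p)\mathbf 1_{p\mid k}.
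\]
For $\EE_0$, the event $p\mid k$ has probability $1/p+O(p^{-2})$. On this event $P_p=0$ and $L_p(\frac12,k)=1$. On the units we have $L_p(\frac12,k)=1+P_p+O(1/p)$. There $P_p$ has mean $0$ and, because $\chi_\fp^2$ is non-principal, mean square $(2/p)\mathbf 1_{p\text{ split}}$. Expanding the exponential, we get for bounded real $\alpha,\beta$
\begin{equation}\label{eq:mgf}
\EE_\nu e^{\alpha P_p-\beta T_p}=1+\frac{(\alpha^2+2\nu\alpha)\mathbf 1_{p\text{ split}}+c_p^{-\beta}-1}p+O(p^{-3/2}).
\end{equation}

\subsubsection{Blocks of primes}
Fix $r$ and $\beta$, and put $J=\max(1,r,\beta)$ and $J_1=e^3J$. We will choose a large integer $\ell$, and then a small $\delta'>0$, both independent of $X$. For $j\geq0$ put
\[
y_j=X^{\delta'e^{-j}},\qquad\ell_j=2(\ell+j),\qquad\mathsf P_j=\sum_{y_{j+1}<p\leq y_j}P_p,\qquad\mathsf T_j=\sum_{y_{j+1}<p\leq y_j}T_p,
\]
where $p\nmid N_0$. Sums and products over $j$ run over the $O(\log\log X)$ indices with $y_j\geq5$. Different blocks are independent for both $\EE_0$ and $\EE_1$.

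The sum of $1/p$ over a block is bounded by an absolute constant. So \eqref{eq:mgf} gives, for bounded real $\alpha, \beta'$ and uniformly in $j$, $\ell$ and $\delta'$,
\begin{equation}\label{eq:block}
\EE_\nu e^{\alpha\mathsf P_j-\beta'\mathsf T_j}\asymp1.
\end{equation}
By \eqref{eq:mgf} and Mertens' theorem in arithmetic progressions, we also have
\begin{equation}\label{eq:product}
\prod_j\EE_\nu e^{\alpha\mathsf P_j-\beta\mathsf T_j}\asymp_{\delta'}(\log X)^{\alpha^2/2+\nu\alpha+\theta(\beta)}.
\end{equation}
An integer $k\leq4X$ has $O_{\delta'}(1)$ prime factors greater than $y_0$. Hence, for $k \in \cS$ with $k\leq4X$,
\begin{equation}\label{eq:u}
t(k)^{-\beta}\asymp u(k):=\prod_je^{-\beta\mathsf T_j(k)}.
\end{equation}

\subsubsection{Polynomial approximations}
Write $\exp_l(x)=\sum_{i\leq l}x^i/i!$. For even $l$ this is positive on $\R$, and for $y\geq0$ it satisfies $e^{-y}\leq\exp_l(-y)\leq e^{-y}+y^l/l!$. For $|\alpha|\leq J$ define
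\[
F_j(\alpha)=\exp_{\ell_j}(\alpha\mathsf P_j)+\left(\frac{J_1\mathsf P_j}{\ell_j}\right)^{\ell_j},\qquad U_j=\exp_{\ell_j}(-\beta\mathsf T_j),\qquad\Delta_j=\frac{(\beta\mathsf T_j)^{\ell_j}}{\ell_j!}.
\]
Telescoping the difference of the two products gives
\begin{equation}\label{eq:sieve}
\prod_jU_j-\sum_i\Delta_i\prod_{j\neq i}U_j\ \leq\ u\ \leq\ \prod_jU_j.
\end{equation}
Let $\mathsf P_j^\flat$ equal $\mathsf P_j$ if $|\mathsf P_j|\leq\ell_j/J_1$, and $0$ otherwise. Put $\mathsf P^\flat=\sum_j\mathsf P_j^\flat$.

\begin{lemma}\label{lem:majorant}
For $|\alpha|\leq J$ we have $\exp(\alpha\mathsf P_j^\flat)\leq F_j(\alpha)$. If $r>1$ and $r'=r/(r-1)$, then
\[
\exp_{\ell_j}((r-1)\mathsf P_j)^{r'}\leq(1+e^{-\ell_j})^{r'}\widetilde F_j,\qquad\text{where }\widetilde F_j=F_j(r)+\left(\frac{2J_1\mathsf P_j}{\ell_j}\right)^{\lceil r'\rceil\ell_j}.
\]
\end{lemma}

\begin{proof}
Write $x=\mathsf P_j$ and $l=\ell_j$. Suppose first that $|x|\leq l/J_1$. Then $|\alpha x|\leq e^{-3}l$, so
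\[
|e^{\alpha x}-\exp_l(\alpha x)|\leq\frac{|\alpha x|^l}{l!}\leq\left(\frac{e|\alpha x|}l\right)^l.
\]
The right side is at most $(J_1x/l)^l$, which gives the first claim. It is also at most $e^{-2l}\leq e^{-l}e^{\alpha x}$. Taking $\alpha=r-1$ and using $e^{rx}\leq F_j(r)$ gives the second claim.

Now suppose that $|x|>l/J_1$. Then $F_j(\alpha)\geq1$, which is the first claim. The second follows from
\[
\exp_l((r-1)x)\leq\left(\frac{J_1x}l\right)^l\sum_{i\geq0}\frac{(Jl/J_1)^i}{i!}\leq\left(\frac{2J_1x}l\right)^l.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:expect}
Let $|\alpha|\leq J$, and let $G_j$ be $F_j(\alpha)$ or $\exp_{\ell_j}(\alpha\mathsf P_j)$, or $\widetilde F_j$ if $\alpha=r>1$. Then
\[
\EE_\nu(G_jU_j)=\big(1+O(e^{-\ell_j})\big)\EE_\nu e^{\alpha\mathsf P_j-\beta\mathsf T_j},\qquad\EE_\nu(G_j\Delta_j)\ll e^{-\ell_j},
\]
with constants independent of $\ell$ and $\delta'$. If $\delta'$ is small enough in terms of $\ell$, then the non-negative functions $\prod_jG_jU_j$ and $G_i\Delta_i\prod_{j\neq i}G_jU_j$ are short.
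\end{lemma}

\begin{proof}
For $y\geq0$ we have $(y/l)^l\leq\sum_{i\geq l}y^i/i!\leq e^{-l}e^{ey}$. It follows that $G_jU_j-e^{\alpha\mathsf P_j-\beta\mathsf T_j}$ and $G_j\Delta_j$ are both
\[
\ll e^{-\ell_j}\exp\big(J_2(|\mathsf P_j|+\mathsf T_j)\big),
\]
where $J_2$ only depends on $r$ and $\beta$. The first assertion now follows from \eqref{eq:block}.

Each of $\mathsf P_j$ and $\mathsf T_j$ is a combination of characters $\chi_\fl$ with $\Nm\fl\leq y_j^2$, and the absolute values of the coefficients sum to at most $y_j^2$. The factor with index $j$ is a polynomial in $\mathsf P_j,\mathsf T_j$ of degree $O(\ell_j)$ with coefficients of total size $e^{O(\ell_j)}$. So for the whole product, both the norms and the total size of the coefficients are at most $\prod_jy_j^{O(\ell_j)}=X^{O(\delta'\ell)}$.
\end{proof}

We fix $\ell$ so large that the factors $1+O(e^{-\ell_j})$ above are at least $\frac12$, and that
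\begin{equation}\label{eq:half}
\sum_i\frac{\EE_\nu(G_i\Delta_i)}{\EE_\nu(G_iU_i)}\leq\frac12.
\end{equation}
This is possible by \eqref{eq:block}. We then fix a sufficiently small $\delta'$.

\subsubsection{Summary}
Recall that $L_k\geq0$. Combining \eqref{eq:product}, \eqref{eq:sieve} and Lemmas \ref{lem:model}, \ref{lem:majorant} and \ref{lem:expect}, we obtain for $\nu\in\{0,1\}$ and $|\alpha|\leq J$
\begin{equation}\label{eq:key}
\sum_{k\in\cS}L_k^\nu\,e^{\alpha\mathsf P^\flat(k)}u(k)\Phi(k/X)\ll X(\log X)^{\alpha^2/2+\nu\alpha+\theta(\beta)},
\end{equation}
where $L_k^0=1$.

\subsection{Moments}
We prove Proposition \ref{prop:moments}. By \eqref{eq:u} we may replace $t(k)^{-\beta}$ by $u(k)$. All sums in this subsection are over $k\in\cS$, with the weight $\Phi(k/X)$.

\subsubsection{Upper bound}
For $0<r\leq1$, H\"older's inequality gives
\[
\sum L_k^ru\leq\Big(\sum L_ke^{(r-1)\mathsf P^\flat}u\Big)^r\Big(\sum e^{r\mathsf P^\flat}u\Big)^{1-r}.
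\]
By \eqref{eq:key}, this is $O(X)$ times $\log X$ to the power
\begin{equation}\label{eq:exponent}
r\left(\frac{r^2-1}2+\theta(\beta)\right)+(1-r)\left(\frac{r^2}2+\theta(\beta)\right)=\frac{r(r-1)}2+\theta(\beta).
\end{equation}

\subsubsection{Lower bound}
Let $r\geq1$, $n_0=2$ and $w_0=1$. Put $G_j=\exp_{\ell_j}((r-1)\mathsf P_j)$ and $G=\prod_jG_j>0$. By the left inequality in \eqref{eq:sieve}, the case of equality in Lemma \ref{lem:model}(2), and \eqref{eq:half},
\[
\sum L_kGu\geq\frac{C_1X}2\prod_j\EE_1(G_jU_j)-O(X^{1-\delta/3})\gg X(\log X)^{(r^2-1)/2+\theta(\beta)}.
\]
The last step uses Lemma \ref{lem:expect} and \eqref{eq:product}. If $r=1$, then $G=1$ and we are done. If $r>1$, then Lemmas \ref{lem:model}, \ref{lem:majorant} and \ref{lem:expect} give
\[
\sum G^{r'}u\ll\sum\prod_j\widetilde F_jU_j\ll X(\log X)^{r^2/2+\theta(\beta)}.
\]
By H\"older's inequality,
\[
\sum L_k^ru\geq\Big(\sum L_kGu\Big)^r\Big(\sum G^{r'}u\Big)^{1-r},
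\]
and the exponent of $\log X$ is again \eqref{eq:exponent}. This proves Proposition \ref{prop:moments}. \qed

\subsection{Distribution}
We prove Proposition \ref{prop:clt}. Averages are over $k\in\cS\cap[X,2X]$, and ``almost all'' allows $o(X)$ exceptions. We use the blocks constructed above for $r=1$ and the trivial weight $u=1$.

\subsubsection{Comparison with a sum over primes}
By \eqref{eq:key} with $\nu=1$ and $\alpha=-1$, the average of $L_ke^{-\mathsf P^\flat}$ is $\ll(\log X)^{-1/2}$. By Markov's inequality, almost all $k$ satisfy
\[
\log L_k\leq\mathsf P^\flat-\tfrac12\log\log X+(\log\log X)^{1/4},
\]
where $\log0=-\infty$. Next, we have $|\mathsf P_j-\mathsf P_j^\flat|\leq(J_1/\ell_j)^3\mathsf P_j^4$. By Lemma \ref{lem:model}(1) and \eqref{eq:block}, the average of $|\mathsf P^\flat-\sum_{p\leq y_0}P_p|$ is therefore $\ll\sum_j\ell_j^{-3}\ll1$.

Put $z=X^{1/\log\log X}$. The $P_p$ are independent with mean zero for $\EE_0$. So, by Lemma \ref{lem:model}(1) again, the mean square of $\sum_{z<p\leq y_0}P_p$ is $\ll\log\log\log X$. Finally, $\log t(k)\geq\sum_{p\leq z}T_p$. Altogether, almost all $k$ satisfy
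\begin{equation}\label{eq:compare}
\log\big(L_kt(k)^{-\beta}\big)\leq\mathsf Y-\tfrac12\log\log X+3(\log\log X)^{1/4},\qquad\mathsf Y=\sum_{p\leq z}(P_p-\beta T_p).
\end{equation}

\subsubsection{The limit law}
For $\EE_0$, the variable $\mathsf Y$ is a sum of independent, uniformly bounded variables. Since $P_pT_p=0$ and $\EE_0P_p=0$, its mean and variance are
\[
-\beta d_*\log c_*\cdot\log\log X\qquad\text{and}\qquad(1+\beta^2d_*\log^2c_*)\log\log X,
\]
each up to $O(\log\log\log X)$. Every higher cumulant is $O(\log\log X)$, so the normalized moments of $\mathsf Y$ tend to those of the standard Gaussian. Each fixed power of $\mathsf Y-\EE_0\mathsf Y$ is short when $X$ is large. By Lemma \ref{lem:model}(1) and the method of moments, $\mathsf Y$ is asymptotically Gaussian on $\cS\cap[X,2X]$ with this mean and variance. Proposition \ref{prop:clt} now follows from \eqref{eq:compare}. \qed

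\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{thm:moments} and \ref{thm:sha}]
Take $\beta=0$ for Theorem \ref{thm:moments}. For Theorem \ref{thm:sha}, take $\beta=r$ and use \eqref{eq:bsd} and the sentence following it. For the upper bounds, apply Proposition \ref{prop:moments} to each of the finitely many families in \S\ref{sssec:reduce}(1), and sum over dyadic ranges. For the lower bounds, keep only one family $k_1\cS$ of root number $+1$ from \S\ref{sssec:reduce}(3), and apply Proposition \ref{prop:moments} with $X/(4k_1)$ in place of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
By \S\ref{sssec:reduce}(2) and (3), it suffices to prove the two bounds with $\cF^+(X)$ replaced by $k_1\cS\cap[1,X]$, for one family with $n_0=2$. Discard the $k\leq X/\log X$ and split the others into dyadic ranges. On these ranges $\log\log k=\log\log X+o(1)$. A bounded change in the logarithms alters $V$ by $o(1)$. So the first bound follows from Proposition \ref{prop:clt} with $\beta=0$, and the second from the case $\beta=1$ together with \eqref{eq:bsd}.
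\end{proof}

\end{document}
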